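\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\HH{\mathbb{H}}
\def\E{\mathbb{E}}
\def\OO{\mathcal{O}}
\def\N{\mathcal{N}}
\def\PP{\mathcal{P}}
\def\QQ{\mathcal{Q}}
\def\CC{\mathcal{C}}
\def\BB{\mathcal{B}}
\def\GG{\mathcal{G}}
\def\e{\epsilon}
\def\PGL{\mathrm{PGL}}
\DeclareMathOperator{\im}{Im}

\title{Multiplicativity, Knots, and Nodal Domains on Bianchi Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Hecke--Maass cusp form on a Bianchi orbifold with large spectral parameter $t$ has at least $t^{1+\delta}$ nodal domains. Moreover any closed connected surface in $\R^3$, however knotted, occurs at least $t^{1+\delta}$ times as a component of the nodal set, where $\delta>0$ depends on the surface. The results are unconditional and have no exceptional subsequence.
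\end{abstract}

\maketitle

\section{Introduction}

Let $\HH^3=\{(z,y): z\in\C,\ y>0\}$ be hyperbolic space, with metric $(|dz|^2+dy^2)/y^2$. Fix an imaginary quadratic field $F$ of discriminant $D$ and ring of integers $\OO$. The Bianchi orbifold
\[
M=\PGL_2(\OO)\backslash\HH^3
\]
is noncompact and has finite volume. We consider real valued cusp forms $\phi$ on $M$ with
\[
\Delta\phi+(1+t^2)\phi=0,\qquad t>0.
\]
The nodal set of $\phi$ is $\phi^{-1}(0)$. The components of its complement are the nodal domains, and $\N(\phi)$ denotes their number.

On a closed three-manifold Courant's theorem bounds this number by $O(t^3)$, but nothing forces it to grow. Jung and Zelditch \cite{JZ2} showed that for a generic Kaluza--Klein metric on a nontrivial circle bundle over a surface, almost all eigenfunctions have exactly two nodal domains. Hoffmann-Ostenhof conjectured that every Riemannian manifold has at least \emph{some} sequence of eigenfunctions along which $\N(\phi)\to\infty$ (see \cite{JZ1}). We know of no published proof of this for any hyperbolic three-manifold of finite volume. We will show that on $M$ it holds along the entire sequence of Hecke--Maass forms.

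By a \emph{Hecke--Maass form} we mean the function on $M$ given by the spherical vector of an everywhere unramified cuspidal automorphic representation of $\PGL_2$ over $F$. Quadratic base change provides infinitely many. If $F$ has class number one, they are the cuspidal joint eigenfunctions of $\Delta$ and the Hecke operators, and they form a basis of the cuspidal subspace of $L^2(M)$. After scaling, such a form has the expansion
\begin{equation}\label{eq:fourier}
\phi(z,y)=\sum_{0\ne\mu\in\OO}\lambda(\mu)\,yK_{it}(\kappa|\mu|y)\,e^{i\kappa\im(\mu z)},\qquad \kappa=\frac{4\pi}{\sqrt{|D|}}.
\end{equation}
The Hecke eigenvalues $\lambda(\mu)$ are real, depend only on the ideal $\mu\OO$, and have $\lambda(1)=1$. If $\mu,\nu$ generate coprime ideals and $\varpi$ generates a prime ideal, then
\begin{equation}\label{eq:hecke}
\lambda(\mu\nu)=\lambda(\mu)\lambda(\nu),\qquad \lambda(\varpi^2)=\lambda(\varpi)^2-1.
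\end{equation}
Blomer and Brumley \cite{BB} proved that
\begin{equation}\label{eq:BB}
|\lambda(\mu)|\le d(\mu)|\mu|^{7/32},
\end{equation}
where $d(\mu)$ is the number of ideals dividing $\mu$. These are the only facts about $\lambda$ that we use.

The expected behaviour of $\N(\phi)$ comes from Berry's random wave model \cite{BERRY}, whose consequences for nodal domains were put forward by Bogomolny and Schmit \cite{BS}. For Gaussian monochromatic waves in three dimensions, Nazarov and Sodin \cite{NS} proved that the number of nodal domains has order $t^3$. By the work of Sarnak and Wigman \cite{SW} and Canzani and Sarnak \cite{CS}, nodal surfaces of every genus occur with positive frequency. One therefore expects a Hecke--Maass form of high energy to have many nodal surfaces of each topological type.

For individual automorphic forms, the known results concern surfaces with a reflection symmetry. The one closest to this paper is the following \cite{GRS}.

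\begin{thm}[Ghosh, Reznikov, Sarnak]\label{GRS}
An even Hecke--Maass cusp form on the modular surface with large spectral parameter $t$ has at least $t/1000$ nodal domains.
\end{thm}

These domains are found in the region $y>t/100$ of the cusp. The same paper produces $\gg_\e t^{1/12-\e}$ nodal domains meeting a fixed compact set, assuming the Lindel\"of hypothesis. Unconditional growth in compact sets is due to Jang and Jung \cite{JJ}, and Zenz \cite{ZENZ} has recently obtained $\gg_\e t^{1/6-\e}$. All of these arguments turn sign changes along the mirror of the reflection into nodal domains by planar topology. That step is not available in dimension three, where two sets of any shape can pass around one another.

We now state our results. Throughout, constants may depend on $F$ but never on $\phi$.

\begin{thm}[The number of nodal domains grows for every form]\label{main}
There is $\delta>0$ such that every Hecke--Maass form on $M$ with $t$ sufficiently large satisfies
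\[
\N(\phi)\ge t^{1+\delta}.
\]
\end{thm}

Pulling back gives Hoffmann-Ostenhof's conjecture for every manifold that finitely covers $M$, for example the complement of the figure-eight knot.

To describe the nodal surfaces we look at $\phi$ on the scale of its wavelength. Write points of $\R^3=\C\times\R$ as $x=(u,v)$, and let $B_R$ be the ball $|x|<R$. For $P=(z,y)\in\HH^3$ put
\[
\iota_P(u,v)=(z+yu/t,\ ye^{v/t}),\qquad \phi_P=\phi\circ\iota_P .
\]
We call the image of $\iota_P(B_R)$ in $M$ the \emph{$R$-cell} at $P$. It is very nearly a ball of radius $R/t$.

\begin{thm}[Every surface occurs]\label{surfaces}
Let $\Sigma\subset\R^3$ be a smoothly embedded closed connected surface. There are $R,\delta>0$ such that for every Hecke--Maass form $\phi$ with $t$ sufficiently large, $M$ contains at least $t^{1+\delta}$ disjoint embedded $R$-cells, each containing a component of the nodal set of $\phi$ which, in the chart $\iota_P$, is isotopic to $\Sigma$.
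\end{thm}

Both theorems follow from the next one.

\begin{thm}[Every wave occurs]\label{waves}
Let $h$ be a real solution of $\Delta h+h=0$ on $\R^3$, and let $R,\e>0$. There is $\delta>0$ such that for every Hecke--Maass form $\phi$ with $t$ sufficiently large, there are at least $t^{1+\delta}$ points $P$, with disjoint embedded $R$-cells, at which
\[
\|c\,\phi_P-h\|_{C^1(B_R)}<\e\qquad\text{for some } c=c_P>0 .
\]
\end{thm}

On round spheres and certain flat tori, Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT} use the high multiplicity of the spectrum to \emph{construct} eigenfunctions that approximate a given wave. In Theorem \ref{waves} the eigenfunction is given, and only the point $P$ can be chosen.

The results have two limitations. The exponent $\delta$ comes from a compactness argument and we do not compute it, so we remain far from the predicted order $t^3$. Also, like the domains in Theorem \ref{GRS}, our nodal domains move up the cusp as $t$ grows. This leaves the following question open.
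\begin{quote}
Does a fixed ball in $M$ contain a nodal domain of every Hecke--Maass form with large enough $t$?
\end{quote}

We now outline the proof of Theorem \ref{waves}. At height $y=t/(\kappa\sqrt L)$ only the terms of \eqref{eq:fourier} with $|\mu|^2<L$ matter. We take $L\to\infty$ with $L=t^{o(1)}$. The \emph{shell} $|\mu|^2=m$ then oscillates vertically with frequency $\sqrt{1-m/L}$. For most $L$ these frequencies satisfy no short approximate linear relation, so along a vertical line $\phi$ behaves like a Gaussian field. It remains to show that $h$ is close to the support of this field, and there are two difficulties.

First, the range $|\mu|^2<t^{o(1)}$ is far too short for $L$-functions to give information, and the mass of $\lambda(\mu)^2$ might concentrate in a few directions. In Section \ref{heckesection} we use multiplicativity to find a scale at which a fixed proportion of the mass is spread out.

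Second, all the terms in one shell share a single phase. The Gaussian field is therefore not stationary, and its covariance depends on the vertical line. In Section \ref{covsection} we show that the dependence is governed by the mass of $\lambda(\mu)^2$ on perpendicular bisectors in the lattice $\OO$, and we control that mass by counting incidences.

The use of a random base point to extract a Gaussian field from a deterministic sum is Bourgain's derandomization \cite{BOUR}, developed further in \cite{BW} and, in higher dimensions, in \cite{RS}. The passage from an event of positive probability to a nodal count follows \cite{NS}. The second relation in \eqref{eq:hecke} is used as in the amplifier of \cite{IS}, and Soundararajan \cite{SOUND} used multiplicativity to compare the mass at different heights of the cusp. Our choice of scale is a version of the P\'olya peaks of function theory.

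\section{Stability of nodal surfaces}\label{stability}

In this section we deduce Theorems \ref{main} and \ref{surfaces} from Theorem \ref{waves}, and we replace the $C^1$ norm by an $L^2$ norm. The first lemma is due to Enciso and Peralta-Salas \cite{EP} and Canzani and Sarnak \cite{CS}. We recall the argument.

\begin{lemma}\label{model}
For $\Sigma$ as in Theorem \ref{surfaces} there are a real solution $h$ of $\Delta h+h=0$ on $\R^3$ and $R,\e>0$ with the following property. If $f$ is smooth and $\|f-h\|_{C^1(B_R)}<\e$, then the zero set of $f$ has a compact component in $B_R$ isotopic to $\Sigma$.
\end{lemma}

\begin{proof}
After an isotopy and a dilation, $\Sigma$ is real analytic and bounds a domain $\Omega$ whose first Dirichlet eigenvalue is $1$. The first eigenfunction $h_0$ extends as a solution to a neighbourhood of $\overline\Omega$, and its normal derivative is nowhere zero on $\Sigma$ by Hopf's lemma. So on a thin collar $\Sigma\times[-a,a]$, the function $h_0$ has nonvanishing derivative in the second variable and opposite signs at the two ends.

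These conditions are open in $C^1$. For any function satisfying them, the zero set in the collar is a graph over $\Sigma$. The union of $\Omega$ and the collar is compact with connected complement, so by the Lax--Malgrange theorem $h_0$ can be approximated there in $C^1$ by a solution $h$ on $\R^3$.
\end{proof}

Theorem \ref{surfaces} follows by applying Theorem \ref{waves} to this $h$. A closed nodal surface inside a cell encloses at least one nodal domain, which gives Theorem \ref{main}.

\emph{From now on $h$ and $R$ are fixed, $\BB=B_{R+1}$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to the real Hilbert space $L^2(\BB)$.}

\begin{lemma}\label{elliptic}
For $t\ge1$, $P\in\HH^3$ and $c>0$,
\[
\|c\phi_P-h\|_{C^1(B_R)}\ll_{h,R}\|c\phi_P-h\|+t^{-1}.
\]
\end{lemma}

\begin{proof}
The function $\phi_P$ is annihilated by
\[
\mathcal L=e^{2v/t}\Delta_u+\partial_v^2-2t^{-1}\partial_v+1+t^{-2}.
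\]
On $\BB$ this operator is uniformly elliptic, with uniformly smooth coefficients, and $\mathcal Lh=O_{h,R}(t^{-1})$. Apply the interior gradient estimate to $c\phi_P-h$.
\end{proof}

\section{Distribution of the Hecke eigenvalues}\label{heckesection}

Define
\[
w_m=\sum_{|\mu|^2=m}\lambda(\mu)^2,\qquad S(T)=\sum_{m\le T}w_m .
\]
A shell has $m^{o(1)}$ elements, so \eqref{eq:BB} gives
\begin{equation}\label{eq:upper}
\sum_{|\mu|^2=m}|\lambda(\mu)|\ll m^{1/8},\qquad w_m\ll m^{1/4}.
\end{equation}

Call a rational prime $p$ \emph{principal} if $p\nmid D$ and $p=|\varpi|^2$ for some $\varpi\in\OO$. Hecke's prime number theorem \cite{HECKE} says that for any fixed disc or square $\Omega\subset\C$,
\begin{equation}\label{eq:PNT}
\#\{\varpi\in\OO\cap\sqrt Y\,\Omega:\ |\varpi|^2\text{ is a principal prime}\}\sim c_F\,\mathrm{area}(\Omega)\frac{Y}{\log Y}
\end{equation}
as $Y\to\infty$, with $c_F>0$. By \eqref{eq:hecke} we have $\lambda(\varpi)^2+\lambda(\varpi^2)^2\ge3/4$. Hence
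\begin{equation}\label{eq:lower}
w_p+w_{p^2}\ge\tfrac34\quad(p\text{ principal}),\qquad S(T)\gg\frac{T^{1/2}}{\log T}\quad(T\ge2).
\end{equation}
If $n$ is a product of principal primes and $(m,n)=1$, then every ideal of norm $n$ is principal. So each element of norm $mn$ can be written as $\mu\nu$, with $|\mu|^2=m$ and $|\nu|^2=n$, in exactly $|\OO^\times|$ ways. In particular
\begin{equation}\label{eq:mult}
w_{mn}=w_mw_n/|\OO^\times| .
\end{equation}

We first find a scale at which $S$ grows regularly.

\begin{lemma}\label{peak}
Let $\PP$ be a finite set of principal primes and let $b\ge1$ be an integer. For $j\ge0$ let $a_j$ be the sum of $w_m$ over those $2^{j-1}<m\le2^j$ with no prime factor in $\PP$. If the integer $J$ is large in terms of $\PP$, then there is $i$ with
\[
J/8\le i\le2J+O(1),\qquad S(2^{i+b})\ll_{\PP,b}a_i .
\]
\end{lemma}

\begin{proof}
Put $\bar a_j=\max_{j'\le j}a_{j'}2^{-j'/3}$. By \eqref{eq:upper}, $\bar a_j\ll2^j$. By \eqref{eq:PNT} and \eqref{eq:lower},
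\[
2^{J/2}/J\ll\sum_{j\le J}a_j\ll2^{J/3}\bar a_J ,
\]
so $\bar a_J\ge2^{J/7}$ for large $J$.

Choose $j_*\ge J$ to maximize $4^{-j}\bar a_j$ over $j\geq J$. Then $4^{-J}\le4^{-j_*}\bar a_{j_*}\ll2^{-j_*}$, so $j_*\le2J+O(1)$. Choose $i\le j_*$ with $a_i2^{-i/3}=\bar a_{j_*}$. Then $2^{J/7}\le\bar a_{j_*}=\bar a_i\ll2^i$, so $i\ge J/8$ for large $J$.

For $j\le i+b$ the choice of $j_*$ gives
\[
a_j2^{-j/3}\le\bar a_{j_*+b}\le4^b\bar a_{j_*}=4^ba_i2^{-i/3}.
\]
So for $T\le2^{i+b}$, the sum of $w_m$ over $m\le T$ with no prime factor in $\PP$ is $O_b\big(a_i(T/2^i)^{1/3}\big)$. Let $n$ run over the products of primes in $\PP$. By \eqref{eq:mult} and \eqref{eq:upper},
\[
S(2^{i+b})\ll_ba_i\sum_nw_nn^{-1/3}\ll a_i\prod_{p\in\PP}(1-p^{-1/12})^{-1}.\qedhere
\]
\end{proof}

Say that a probability measure on the closed unit disc is \emph{$\eta$-diffuse} if every disc of radius $r\ge\eta$ has measure at most $C_0r^2$. Here $C_0$ is a constant depending only on $F$, which is fixed in the next proof.

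\begin{prop}[A fixed proportion of the mass is diffuse]\label{weights}
For $0<\eta<1/2$ there is $C=C(\eta)$ with the following property. For every Hecke--Maass form and every $Z\ge C$ there are $X\in[Z,Z^{17}]$ and weights $\omega_m$, vanishing for $m>X/2$, such that
\begin{equation}\label{eq:omega}
0\le\omega_m\le\frac{C}{S(2X)},\qquad\sum_m\omega_mw_m=1,
\end{equation}
and such that for every $L\in[X,2X]$ the measure
\[
\sigma_L=\sum_\mu\omega_{|\mu|^2}\,\lambda(\mu)^2\,\delta_{\mu/\sqrt L}
\]
is $\eta$-diffuse.
\end{prop}

\begin{proof}
Let $\PP$ be the set of principal primes in $(Y,2Y]$. Apply \eqref{eq:PNT} to a finite grid of squares of side $\eta$. We may then fix $Y=Y(\eta)$ so that $\PP\neq\emptyset$ and, for $r\ge\eta$, any disc of radius $r\sqrt Y$ contains $O(r^2|\PP|)$ elements $\varpi$ with $|\varpi|^2\in\PP$. The implied constant does not depend on $\eta$.

If $w_p\ge\eta$ for at least half of the $p\in\PP$, let $\QQ$ be the set of these primes and put $f=1$. Otherwise let $\QQ=\{p\in\PP:w_p<\eta\}$ and put $f=2$. In the second case $\lambda(\varpi)^2<\eta$ whenever $|\varpi|^2=p\in\QQ$, so \eqref{eq:hecke} gives
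\begin{equation}\label{eq:case2}
\lambda(\varpi^2)^2>\tfrac14,\qquad w_{p^2}>\tfrac12,\qquad\lambda(p)^2=\lambda(\varpi)^2\lambda(\bar\varpi)^2<\eta^2 .
\end{equation}
In both cases $|\QQ|\ge|\PP|/2$, and $w_{p^f}\ge\eta$ for $p\in\QQ$. Consider the probability measure
\[
\tau=\frac1{|\QQ|}\sum_{p\in\QQ}\frac1{w_{p^f}}\sum_{|\nu|^2=p^f}\lambda(\nu)^2\,\delta_{\nu/Y^{f/2}},
\]
whose atoms have mass at most $1/|\QQ|$.

We claim that $\tau$ gives mass $O(r^2)$ to any disc of radius $r\ge\eta$. For $f=1$ this follows from the choice of $Y$. For $f=2$, the elements of norm $p^2$ have the form $\gamma p$ or $\gamma\varpi^2$, with $\gamma\in\OO^\times$ and $|\varpi|^2=p$. By \eqref{eq:case2} those of the first kind have total mass at most $12\eta^2$. If $\gamma\varpi^2$ and $\gamma\varpi'^2$ lie in one disc of radius $rY$, then $|\varpi-\varpi'||\varpi+\varpi'|\le2rY$, so $\varpi'$ is within $2r\sqrt Y$ of $\pm\varpi$. The claim again follows from the choice of $Y$.

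Now apply Lemma \ref{peak} with $J=\lceil8\log_2Z\rceil$ and the least $b$ such that $2^b\ge16Y^2$. Put $X=2^{i+1}(2Y)^f$. Then $Z\le X\ll_\eta Z^{16}$ and $S(2X)\ll_\eta a_i$. For $p\in\QQ$, and for $2^{i-1}<m\le2^i$ with no prime factor in $\PP$, set
\[
\omega_{mp^f}=\frac{|\OO^\times|}{a_i\,|\QQ|\,w_{p^f}} .
\]
Let all other weights be zero. The integers $mp^f$ are distinct and at most $X/2$, and \eqref{eq:omega} follows from $w_{p^f}\geq\eta$ and \eqref{eq:mult}.

By multiplicativity, $\sigma_L$ is an average of the images of $\tau$ under multiplication by numbers $\mu Y^{f/2}/\sqrt L$ with $|\mu|^2>2^{i-1}$. Each of these numbers has modulus at least $1/\sqrt{32}$. So $\sigma_L$ gives mass $O(r^2)$ to any disc of radius $r\ge\eta$. The implied constant depends only on $F$, and we take it as $C_0$.
\end{proof}

\section{Independence of the vertical frequencies}\label{diophantine}

\emph{In Sections \ref{diophantine} to \ref{gauss} we fix $\eta$ and consider a sequence of Hecke--Maass forms, together with numbers $Z$, such that}
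\begin{equation}\label{eq:sequence}
t\to\infty,\qquad Z\to\infty,\qquad Z=t^{o(1)}.
\end{equation}
We take $X$ and $\omega_m$ from Proposition \ref{weights}, so that $X\to\infty$ and $X=t^{o(1)}$. We write $S=S(2X)$. For $L\in[X,2X]$ and integers $1\le m<L$ put
\[
k_m=\sqrt{1-m/L}.
\]

\begin{lemma}\label{admissible}
There are integers $q\to\infty$ such that all $L\in[X,2X]$ outside a set of measure $o(X)$ have the following properties.
\begin{enumerate}
\item The distance from $L$ to $\Z$ is at least $1/X$.
\item If the integers $n_m$ satisfy $0<\sum_{m<L}|n_m|\le q$, then $\big|\sum_{m<L}n_mk_m\big|\ge t^{-1/4}$.
\end{enumerate}
\end{lemma}

We call such $L$ \emph{admissible}.

\begin{proof}
The first condition excludes measure $O(1)$. For the second it is enough, by a diagonal argument, to treat a fixed $q$. Fix $m_1<\dots<m_l<2X$ and nonzero integers $n_1,\dots,n_l$ with $\sum|n_j|\le q$. The product over all choices of signs
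\[
Q(L)=\prod_{\pm}\Big(\sum_{j=1}^l\pm n_j\sqrt{L-m_j}\Big)
\]
is a polynomial in $L$ with integer coefficients and degree at most $2^q$. Each factor is analytic on $L>m_l$, and its derivative is unbounded as $L\downarrow m_l$. So no factor vanishes identically, and $Q\neq0$.

Suppose that $L\in[X,2X]$, $L>m_l$ and $|\sum_jn_jk_{m_j}|<t^{-1/4}$. Every factor of $Q(L)$ is $O_q(\sqrt X)$, so $|Q(L)|\le t^{-1/5}$ for large $t$. The leading coefficient of $Q$ has modulus at least $1$, so $L$ lies within $t^{-1/(5\cdot2^q)}$ of a root of $Q$. There are only $O_q(X^q)=t^{o(1)}$ choices of the $m_j$ and $n_j$. The total measure excluded therefore tends to zero.
\end{proof}

\section{The wave expansion in the cusp}\label{expansion}

Put $\mathcal K(\xi)=(t/2\pi)^{1/2}e^{\pi t/2}K_{it}(t\xi)$. We use the uniform asymptotics of Balogh \cite{BAL} (see also \cite[Section 3]{GRS}). If $t|1-\xi|^{3/2}\ge1$, then for $0<\xi<1$
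\begin{equation}\label{eq:osc}
\mathcal K(\xi)=(1-\xi^2)^{-1/4}\Big\{\sin\Big(t\Phi(\xi)+\frac\pi4\Big)+O\big(t^{-1}(1-\xi)^{-3/2}\big)\Big\},
\end{equation}
while for $\xi>1$
\begin{equation}\label{eq:decay}
\mathcal K(\xi)\ll(\xi^2-1)^{-1/4}e^{-t\Phi(\xi)}.
\end{equation}
Here $\Phi(\xi)=\big|\int_1^\xi|1-r^2|^{1/2}\,dr/r\big|$.

Define the real valued functions
\[
g_m(z)=\sum_{|\mu|^2=m}\lambda(\mu)e^{i\kappa\im(\mu z)},\qquad z\in\C/\OO .
\]
Given $z$ and $L$, let $y_L=t/(\kappa\sqrt L)$. For $m<L$ let $\theta_m=t\Phi(\sqrt{m/L})+\pi/4$, and define real functions $U_m,V_m$ on $\BB$ by
\[
(U_m+iV_m)(u,v)=(Sk_m)^{-1/2}\,g_m\Big(z+\frac{u}{\kappa\sqrt L}\Big)\,e^{ik_mv}.
\]
Finally, for real $s$ put
\begin{equation}\label{eq:W}
W_s=\sum_{m<L}\big(U_m\sin(\theta_m-k_ms)-V_m\cos(\theta_m-k_ms)\big).
\end{equation}

\begin{lemma}\label{wkb}
Let $L$ be admissible, $0\le s\le t^{1/3}$ and $P=(z,y_Le^{s/t})$. Then for a suitable $c>0$ we have $c\phi_P=W_s+o(1)$ on $\BB$, uniformly in $z$, $L$ and $s$.
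\end{lemma}

\begin{proof}
Take $c=(t/2\pi S)^{1/2}e^{\pi t/2}/y_L$ and write $\xi_m=\sqrt{m/L}\,e^{(s+v)/t}$. Then \eqref{eq:fourier} reads
\[
c\phi_P(u,v)=e^{(s+v)/t}S^{-1/2}\sum_{m\ge1}\mathcal K(\xi_m)\,g_m\Big(z+\frac{e^{s/t}u}{\kappa\sqrt L}\Big).
\]
Since $L$ is admissible and $(s+v)/t\ll t^{-2/3}$, the number $\xi_m-1$ has the sign of $m-L$, and $|\xi_m-1|\gg X^{-2}$.

For $m>L$ this gives $\Phi(\xi_m)\gg X^{-3}\xi_m\gg X^{-4}\sqrt m$. By \eqref{eq:upper} and \eqref{eq:decay} these terms contribute $o(1)$ in total.

For $m<L$ we have $k_m\gg1/X$. Using $\xi\Phi'(\xi)=-\sqrt{1-\xi^2}$ we find
\[
\sqrt{1-\xi_m^2}=k_m+O(Xt^{-2/3}),\qquad t\Phi(\xi_m)+\frac\pi4=\theta_m-k_m(s+v)+O(Xt^{-1/3}).
\]
Insert these in \eqref{eq:osc}, and replace the remaining factors $e^{(s+v)/t}$ and $e^{s/t}$ by $1$. By \eqref{eq:upper} the total error is $O(X^{O(1)}t^{-1/3})=o(1)$, and the main term is $W_s(u,v)$.
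\end{proof}

\section{Covariance estimates}\label{covsection}

For a probability measure $\sigma$ on the closed unit disc, let $\CC_\sigma$ be the operator on $L^2(\BB)$ with kernel
\[
\CC_\sigma(x,x')=\int\cos\big(\im\zeta(u-u')\big)\cos\big(\sqrt{1-|\zeta|^2}\,(v-v')\big)\,d\sigma(\zeta).
\]

\begin{lemma}\label{range}
For every $\e>0$ there are $\eta_0,\Lambda>0$, depending also on $h$ and $R$, with the following property. For every $\eta_0$-diffuse $\sigma$ there is $\psi\in L^2(\BB)$ with $\|\psi\|\le\Lambda$ and $\|\CC_\sigma\psi-h\|<\e$.
\end{lemma}

\begin{proof}
If not, there are $\frac1n$-diffuse measures $\sigma_n$ for which the conclusion fails with $\Lambda=n$. Pass to a weak limit $\sigma$. It gives mass at most $C_0r^2$ to every open disc of radius $r$, so it is absolutely continuous.

Define unit vectors $\xi_\pm(\zeta)\in\R^3$ by $\xi_\pm(\zeta)\cdot x=\im(\zeta u)\pm\sqrt{1-|\zeta|^2}\,v$. With $\widehat\psi(\xi)=\int_\BB\psi(x)e^{i\xi\cdot x}dx$ we have
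\[
\langle\CC_\sigma\psi,\psi\rangle=\frac12\int\Big(|\widehat\psi(\xi_+(\zeta))|^2+|\widehat\psi(\xi_-(\zeta))|^2\Big)\,d\sigma(\zeta).
\]
Suppose $\CC_\sigma\psi=0$. Then the analytic function $\widehat\psi$ vanishes on a subset of the unit sphere of positive area, and hence on the whole sphere. So $\psi$ is orthogonal to every superposition of plane waves of frequency one. Each term in the spherical harmonic expansion of $h$ is such a superposition, and therefore $\psi\perp h$.

As $\CC_\sigma$ is self-adjoint, $h$ lies in the closure of its range. Choose $\psi$ with $\|\CC_\sigma\psi-h\|<\e$. The kernels of $\CC_{\sigma_n}$ converge pointwise and boundedly to that of $\CC_\sigma$, so $\CC_{\sigma_n}\psi\to\CC_\sigma\psi$. This is a contradiction for large $n$.
\end{proof}

The operator that is actually available on the vertical line over $z$ is
\begin{equation}\label{eq:Cz}
\CC_{z,L}\,\psi=\sum_mSk_m\omega_m\big(\langle\psi,U_m\rangle U_m+\langle\psi,V_m\rangle V_m\big).
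\end{equation}
We show that it is usually close to $\CC_{\sigma_L}$. Write $\E_z$ for the average over $\C/\OO$.

\begin{lemma}[Key Lemma on shells]\label{key}
Uniformly for $L\in[X,2X]$ and $x,x'\in\BB$,
\[
\E_z\,|\CC_{z,L}(x,x')-\CC_{\sigma_L}(x,x')|^2\ll\eta+o(1),
\]
where the implied constant depends only on $F$.
\end{lemma}

\begin{proof}
Put $\varrho(\mu)=\omega_{|\mu|^2}\lambda(\mu)^2$. This is an even probability measure on $\OO$. The kernel of $\CC_{z,L}$ is
\[
\sum_m\omega_m\cos\big(k_m(v-v')\big)\sum_{|\mu|^2=|\mu'|^2=m}\lambda(\mu)\lambda(\mu')\,e^{i\im(\mu u-\mu'u')/\sqrt L}\,e^{i\kappa\im((\mu-\mu')z)} .
\]
View this as a Fourier series in $z$. Its constant term is $\CC_{\sigma_L}(x,x')$.

For $0\ne d\in\OO$ let $\ell_d=\{\zeta\in\C:|\zeta|=|\zeta-d|\}$. The terms with $\mu-\mu'=d$ have $\mu\in\ell_d$, and the involution $\mu\mapsto d-\mu$ preserves $\ell_d$. So by Cauchy--Schwarz the $d$th Fourier coefficient has modulus at most
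\[
\sum_{\mu\in\ell_d}\varrho(\mu)^{1/2}\varrho(d-\mu)^{1/2}\le\varrho(\ell_d).
\]
By Parseval it suffices to prove that
\begin{equation}\label{eq:lines}
\sum_{d\ne0}\varrho(\ell_d)^2\ll\eta+o(1).
\end{equation}

A point $\mu$ lies on $\ell_d$ only if $\mu-d$ is in the same shell as $\mu$. Hence
\[
\sum_{d\ne0}\varrho(\ell_d)\ll X^{1/100}.
\]
Call $\ell_d$ \emph{heavy} if $\varrho(\ell_d)>X^{-1/20}$. The lines that are not heavy contribute $O(X^{-1/25})$ to \eqref{eq:lines}. The number $N$ of heavy lines is $O(X^{3/50})$.

Different $d$ give different lines, and two lines share at most one point. By \eqref{eq:upper}, \eqref{eq:lower} and \eqref{eq:omega}, $\max\varrho\ll_\eta X^{-1/4}\log X$. Inclusion--exclusion now gives
\[
\sum_{\ell_d\text{ heavy}}\varrho(\ell_d)\le1+N^2\max\varrho=1+o(1).
\]
Finally, a chord of the unit disc is covered by $O(1/\eta)$ discs of radius $\eta$. Since $\sigma_L$ is $\eta$-diffuse, $\varrho(\ell_d)\ll\eta$ for every $d$. This proves \eqref{eq:lines}.
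\end{proof}

\section{The Gaussian limit}\label{gauss}

Fix $\e>0$ and let $\eta_0,\Lambda$ be as in Lemma \ref{range}. \emph{We now specify $\eta$.} By Lemma \ref{key} and Chebyshev's inequality we can choose $\eta\le\eta_0$, depending only on $F$, $h$, $R$ and $\e$, so that eventually, for every $L\in[X,2X]$, the Hilbert--Schmidt bound
\begin{equation}\label{eq:HS}
\|\CC_{z,L}-\CC_{\sigma_L}\|_{\mathrm{HS}}\le\e/\Lambda
\end{equation}
holds for at least nine tenths of $z\in\C/\OO$. Write
\[
E_m=\|U_m\|_{H^1(\BB)}^2+\|V_m\|_{H^1(\BB)}^2 .
\]

\begin{lemma}\label{good}
There is a constant $A$ such that eventually, for all $(z,L)$ in a subset of $\C/\OO\times[X,2X]$ of at least half the total measure, $L$ is admissible and the following hold.
\begin{enumerate}
\item $\sum_{m<L}E_m\le A$.
\item $\max_{m<L}E_m\le X^{-1/20}$.
\item There are real $\alpha_m,\beta_m$ with $\sum(\alpha_m^2+\beta_m^2)\le A$ and
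\[
\Big\|\sum_{m<L}(\alpha_mU_m+\beta_mV_m)-h\Big\|<2\e .
\]
\end{enumerate}
\end{lemma}

We call the pairs $(z,L)$ in this subset \emph{good}.

\begin{proof}
The functions $U_m$ and $V_m$ are sums of plane waves of frequency one, so Parseval gives $\E_zE_m\ll_Rw_m/(Sk_m)$. For $0<\rho\le1$, integrating over those $L\in[X,2X]$ with $L>m$ and $k_m\le\rho$ gives
\[
\frac1X\int\frac{dL}{k_m}\le\frac1X\int_m^{m+2X\rho^2}\Big(\frac{2X}{L-m}\Big)^{1/2}dL=4\rho .
\]
Since $\sum_{m\le2X}w_m=S$, the mean over $(z,L)$ of $\sum_{k_m\le\rho}E_m$ is $O_R(\rho)$.

Take $\rho=1$. By Markov's inequality, (1) holds for nine tenths of the pairs if $A$ is large enough.

Take $\rho=X^{-1/10}$. For all but a proportion $o(1)$ of the pairs, (2) then holds for those $m$ with $k_m\le\rho$. For the other $m$, \eqref{eq:upper} and \eqref{eq:lower} give
\[
E_m\ll_RX^{1/10}X^{1/4}/S\ll X^{-3/20}\log X ,
\]
which is eventually smaller than $X^{-1/20}$.

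Suppose finally that (1) and \eqref{eq:HS} hold. Take $\psi$ from Lemma \ref{range} with $\sigma=\sigma_L$. Then $\|\CC_{z,L}\psi-h\|<2\e$. By \eqref{eq:Cz} and \eqref{eq:omega}, $\CC_{z,L}\psi=\sum(\alpha_mU_m+\beta_mV_m)$ with
\[
\sum(\alpha_m^2+\beta_m^2)\le C^2\Lambda^2\sum E_m .
\]
This gives (3) after enlarging $A$. With Lemma \ref{admissible}, the proportion of pairs excluded is at most $1/5+o(1)$.
\end{proof}

\begin{prop}[Approximation along a vertical line]\label{line}
There is $c_0>0$ such that eventually, for every good pair $(z,L)$, the set
\[
\{s\in[0,t^{1/3}]:\ \|W_s-h\|<3\e\}
\]
has measure at least $c_0t^{1/3}$.
\end{prop}

\begin{proof}
Choose $s$ uniformly in $[0,t^{1/3}]$, so that $W_s$ is a random element of $L^2(\BB)$. If the proposition fails, then along a subsequence there are good pairs for which the probability that $\|W_s-h\|<3\e$ tends to zero. We work along this subsequence.

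Let $\widetilde W$ be obtained from \eqref{eq:W} by replacing the phases $\theta_m-k_ms$ with independent uniform ones. Since $L$ is admissible,
\[
\E\exp\Big(i\sum n_m(\theta_m-k_ms)\Big)\ll t^{-1/12}\qquad\text{when }0<\sum|n_m|\le q .
\]
Expanding a moment of fixed order produces $t^{o(1)}$ bounded terms. So for fixed $\psi\in L^2(\BB)$ and $j\geq1$,
\begin{equation}\label{eq:moments}
\E\langle W_s,\psi\rangle^j=\E\langle\widetilde W,\psi\rangle^j+o(1).
\end{equation}
In the same way $\E\|W_s\|_{H^1}^2=\frac12\sum E_m+o(1)$, which is bounded. By Rellich's theorem the laws of $W_s$ are tight in $L^2(\BB)$. Passing to a subsequence, $W_s$ converges in law to some $W$.

The variable $\langle\widetilde W,\psi\rangle$ is a sum of independent centred terms, each at most $X^{-1/40}\|\psi\|$ in modulus. Its variance is
\[
\mathcal V(\psi)=\frac12\sum_m\big(\langle U_m,\psi\rangle^2+\langle V_m,\psi\rangle^2\big)\le A\|\psi\|^2 .
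\]
Its cumulants of order three and higher therefore tend to zero. By \eqref{eq:moments} and the method of moments, $\langle W,\psi\rangle$ is a centred Gaussian and $\mathcal V(\psi)\to\E\langle W,\psi\rangle^2$. So $W$ is a centred Gaussian element of $L^2(\BB)$.

The functions $h'=\sum(\alpha_mU_m+\beta_mV_m)$ of Lemma \ref{good} have $H^1$ norm at most $A$, and they satisfy $\langle h',\psi\rangle^2\le2A\,\mathcal V(\psi)$. Along a further subsequence they converge in $L^2(\BB)$ to a function $h_\infty$ with
\[
\|h_\infty-h\|\le2\e,\qquad\langle h_\infty,\psi\rangle^2\le2A\,\E\langle W,\psi\rangle^2\quad\text{for all }\psi .
\]
The support of a centred Gaussian measure on a separable Hilbert space is the orthogonal complement of the kernel of its covariance. So $h_\infty$ lies in the support of $W$, and the open event $\|W-h\|<3\e$ has positive probability. By the portmanteau theorem this contradicts the choice of subsequence.
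\end{proof}

\section{Proof of Theorem \ref{waves}}

We first prove a statement about sequences.

\begin{prop}\label{count}
Fix $\e>0$. Along any sequence satisfying \eqref{eq:sequence} there are eventually $\gg tZ$ points $P$, with disjoint embedded $R$-cells, at which $\|c\phi_P-h\|<4\e$ for some $c>0$. The implied constant may depend on the sequence.
\end{prop}

\begin{proof}
Use the coordinates $(z,a)$ with $a=\log y$. Let $\GG$ be the set of
\[
(z,a)\in\C/\OO\times[\log y_{2X},\ \log y_X+1]
\]
such that $P=(z,e^a)$ satisfies $\|c\phi_P-h\|<4\e$ for some $c>0$.

The map $L\mapsto\log y_L$ has derivative $-1/(2L)$. So the good pairs correspond to a set $\GG_0$ of $(z,a)$ with Lebesgue measure $|\GG_0|\gg1$. By Lemma \ref{wkb} and Proposition \ref{line}, each $(z,a)\in\GG_0$ has $(z,a+s/t)\in\GG$ for a proportion at least $c_0$ of $s\in[0,t^{1/3}]$. Fubini's theorem gives
\[
|\GG|\ge c_0|\GG_0|\gg1 .
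\]

In this range $y/t\asymp X^{-1/2}$. So $\iota_P(B_R)$ lies in a box of width $O(X^{-1/2})$ in $z$ and $O(1/t)$ in $a$, and it lies above height $1$. An element of $\PGL_2(\OO)$ that does not fix $\infty$ moves a point of height $y$ to height at most $1/y$. Above height $1$ the only identifications are therefore $z\mapsto\gamma z+\beta$, with $\gamma\in\OO^\times$ and $\beta\in\OO$.

Remove from $\GG$ the points at which $(\gamma-1)z$ is within $O(X^{-1/2})$ of $\OO$ for some unit $\gamma\ne1$. This costs measure $O(1/X)$, and the cells at the remaining points are embedded in $M$. The points whose cells meet a given cell form a set of measure $O(1/(tX))$. Hence a maximal disjoint family of the remaining cells has $\gg tX\ge tZ$ members.
\end{proof}

\begin{proof}[Proof of Theorem \ref{waves}]
Suppose that the theorem fails for some $h$, $R$ and $\e$. Then for every $n$ there is a Hecke--Maass form with $t_n\ge n^n$ for which every family of points as in the theorem has fewer than $t_n^{1+1/n}$ members. Put $Z_n=t_n^{2/n}$, so that \eqref{eq:sequence} holds.

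Apply Proposition \ref{count} with a sufficiently small multiple of $\e$ in place of $\e$, and then Lemma \ref{elliptic}. For large $n$ we obtain a family of points as in the theorem, of size
\[
\gg t_n^{1+2/n}\ge n\,t_n^{1+1/n}.
\]
This is a contradiction.
\end{proof}

By Section \ref{stability}, Theorems \ref{main} and \ref{surfaces} are now proved as well.

\section{Notation}

\subsection{Relations}
\begin{center}
\begin{tabular}{l l}
$f\ll g$ & $|f|\le Cg$ for a constant $C$ independent of $\phi$.\\
$f\asymp g$ & Both $f\ll g$ and $g\ll f$ hold.\\
eventually & For all but finitely many terms of the sequence \eqref{eq:sequence}.
\end{tabular}
\end{center}

\subsection{Symbols}
\begin{center}
\begin{tabular}{l l}
$\phi_P$ & The form $\phi$ rescaled to unit frequency around $P$.\\
$\BB$ & The ball of radius $R+1$ in $\R^3$.\\
$g_m$, $w_m$ & The Fourier sum and the mass of the shell $|\mu|^2=m$.\\
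$S$ & The total mass of the shells with $m\le2X$.\\
$y_L$ & The height at which the shells with $m<L$ oscillate.\\
$k_m$ & The vertical frequency of the $m$th shell at height $y_L$.\\
$\omega_m$, $\sigma_L$ & The weights and the measure of Proposition \ref{weights}.
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{BAL} C. B. Balogh, \emph{Asymptotic expansions of the modified Bessel function of the third kind of imaginary order}, SIAM J. Appl. Math. 15 (1967), 1315--1323.

\bibitem{BERRY} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977), 2083--2091.

\bibitem{BB} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. 174 (2011), 581--605.

\bibitem{BS} E. Bogomolny and C. Schmit, \emph{Percolation model for nodal domains of chaotic wave functions}, Phys. Rev. Lett. 88 (2002), 114102.

\bibitem{BOUR} J. Bourgain, \emph{On toral eigenfunctions and the random wave model}, Israel J. Math. 201 (2014), 611--630.

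\bibitem{BW} J. Buckley and I. Wigman, \emph{On the number of nodal domains of toral eigenfunctions}, Ann. Henri Poincar\'e 17 (2016), 3027--3062.

\bibitem{CS} Y. Canzani and P. Sarnak, \emph{Topology and nesting of the zero set components of monochromatic random waves}, Comm. Pure Appl. Math. 72 (2019), 343--374.

\bibitem{EP} A. Enciso and D. Peralta-Salas, \emph{Bounded solutions to the Allen--Cahn equation with level sets of any compact topology}, arXiv:1506.00940.

\bibitem{EPT} A. Enciso, D. Peralta-Salas and F. Torres de Lizaur, \emph{High-energy eigenfunctions of the Laplacian on the torus and the sphere with nodal sets of complicated topology}, arXiv:1810.09277.

\bibitem{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013), 1515--1568.

\bibitem{HECKE} E. Hecke, \emph{Eine neue Art von Zetafunktionen und ihre Beziehungen zur Verteilung der Primzahlen II}, Math. Z. 6 (1920), 11--51.

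\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995), 301--320.

\bibitem{JJ} S. U. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018), 303--318.

\bibitem{JZ1} J. Jung and S. Zelditch, \emph{Number of nodal domains and singular points of eigenfunctions of negatively curved surfaces with an isometric involution}, arXiv:1310.2919.

\bibitem{JZ2} J. Jung and S. Zelditch, \emph{Boundedness of the number of nodal domains for eigenfunctions of generic Kaluza--Klein 3-folds}, arXiv:1806.04712.

\bibitem{NS} F. Nazarov and M. Sodin, \emph{Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions}, J. Math. Phys. Anal. Geom. 12 (2016), 205--278.

\bibitem{RS} \'A. Romaniega and A. Sartori, \emph{Nodal set of monochromatic waves satisfying the Random Wave Model}, arXiv:2011.03467.

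\bibitem{SW} P. Sarnak and I. Wigman, \emph{Topologies of nodal sets of random band-limited functions}, Comm. Pure Appl. Math. 72 (2019), 275--342.

\bibitem{SOUND} K. Soundararajan, \emph{Quantum unique ergodicity for $\mathrm{SL}_2(\Z)\backslash\HH$}, Ann. of Math. 172 (2010), 1529--1538.

\bibitem{ZENZ} P. Zenz, \emph{Quantitative nodal domain count for Maass forms}, arXiv:2610.31857.

\end{thebibliography}

\end{document}
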